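\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Wst}{\mathrm{W}^*}
\newcommand{\row}{\mathrm{row}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
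\DeclareMathOperator{\orb}{orb}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{Covering entropy and the Peterson--Thom conjecture for Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Peterson--Thom conjecture, now a theorem for free groups, is expected to hold for the von Neumann algebras of all hyperbolic groups. We prove it for every discrete group $\Lambda$ of isometries of hyperbolic $3$-space, in particular for the fundamental groups of closed hyperbolic $3$-manifolds: each diffuse amenable subalgebra of $L(\Lambda)$ lies in a unique maximal amenable subalgebra. More precisely, a subalgebra is amenable if and only if its $1$-bounded entropy in the presence of $L(\Lambda)$ vanishes. We deform $L(\Lambda)$ inside a free product by correcting almost flat connections with free Brownian noise. Evaluating the deformation on random matrices produces a model-theoretic type with positive covering entropy in the sense of Jekel. No strong convergence theorem is used.
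\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Peterson and Thom \cite{PT} conjectured that a diffuse amenable subalgebra of a free group factor is contained in only one maximal amenable subalgebra. Hayes \cite{Hayes2022} used his $1$-bounded entropy \cite{Hayes2018} to reduce this to a strong convergence statement for tensor products of random matrices, which was proved by Belinschi and Capitaine \cite{BelCap} and by Bordenave and Collins \cite{BorCol}; see \cite{HJKE} for consequences. Surface groups are also covered, since their factors are free group factors \cite{ShlFuchsian}.

The same property is conjectured for all hyperbolic groups; see Ariza Mej\'ia, Chifan, Fern\'andez Quero, and Ioana \cite[Conjecture 5.7]{ACFI}, who prove amenable absorption results for subalgebras coming from subgroups. Its analog for equivalence relations is due to Bowen \cite{Bowen}. To our knowledge, the conjecture was not known for any closed hyperbolic $3$-manifold group. These groups have vanishing first $\ell^2$-Betti number, and their factors are strongly $1$-bounded \cite{ShlS1B}, hence are not free group factors.

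Our entropy estimate is phrased using Jekel's covering entropy for types \cite{Jekel}. There, the entropy $h^{\cU}(\cN:\cM)$ of $\cN$ in the presence of $\cM$, taken along a free ultrafilter $\cU$, is expressed as a supremum of entropies of complete types. Moreover, every element of a tracial $\Wst$-algebra is a definable function of the generators. Thus an embedding of $\cM$ into its free product with a semicircular family can be evaluated on Gaussian matrices, however indirectly it was constructed. The resulting random matrices have a limiting type, and it suffices to bound the covering entropy of this one type from below. In this way we obtain the following result, which is proved in \S\ref{subsec:conclusion}.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a discrete subgroup of $\Isom(\HH)$, let $\cM=L(\Lambda)$, and let $\cU$ be a free ultrafilter on $\mathbb{N}$. A $\Wst$-subalgebra $\cN\subseteq\cM$ is amenable if and only if $h^{\cU}(\cN:\cM)=0$.
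\end{theorem}

The Peterson--Thom property follows as it does for free groups \cite{Hayes2022,HJKE}, and so does coarseness of maximal amenable subalgebras.

\begin{corollary}\label{cor:PT}
Let $\Lambda$ be a discrete subgroup of $\Isom(\HH)$ and $\cM=L(\Lambda)$.
\begin{enumerate}[(1)]
\item Every diffuse amenable subalgebra of $\cM$ is contained in a unique maximal amenable subalgebra.
\item If $\cP\subseteq\cM$ is diffuse and maximal amenable, then the $\cP$-bimodule $L^2(\cM)\ominus L^2(\cP)$ embeds into $(L^2(\cP)\otimes L^2(\cP))^{\oplus\infty}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Hayes' entropy $h$ dominates $h^{\cU}$ and vanishes on amenable subalgebras. If $\cN_1\cap\cN_2$ is diffuse, then $h(\cN_1\vee\cN_2:\cM)\le h(\cN_1:\cM)+h(\cN_2:\cM)$ by \cite[Lemma A.12]{Hayes2018}. By the theorem, the amenable subalgebras containing a given diffuse amenable one therefore form a directed family. Their join is amenable, which proves (1).

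The singular subspace of $L^2(\cM)$ is its largest $\cP$-subbimodule disjoint from $L^2(\cP)\otimes L^2(\cP)$. By \cite[Theorem 3.8]{Hayes2018}, it generates an algebra with the same entropy in the presence of $\cM$ as $\cP$. That algebra is amenable by the theorem, so it equals $\cP$. This proves (2).
\end{proof}

\subsection{Deformations without $\ell^2$-cocycles}

Most of the work goes into the deformation. Let $G=\Isom(\HH)$ and fix $o\in\HH$. Let $\cB_G$ be Voiculescu's free Gaussian algebra over the real Hilbert space $L^2(G)\otimes\ell^2$, with the action $\sigma$ induced by left translation.

\begin{theorem}\label{thm:cocycle}
For every $\epsilon>0$, there is a norm-continuous map $g\mapsto w_g$ from $G$ to the unitaries of $\cB_G$ such that
\[
w_{gh}=w_g\sigma_g(w_h),\qquad \norm{w_g-1}\le\epsilon\,d(o,go),\qquad \lim_{g\to\infty}\tau(w_g)=0 .
\]
\end{theorem}

Free stochastic calculus was used to turn cocycles and derivations into deformations by Shlyakhtenko \cite{Shl2009} and by Dabrowski and Ioana \cite{DI}, and flows in auxiliary free variables are a theme of \cite{OpenAI}. A lattice in $G$ has no unbounded $\ell^2$-cocycle to start from. However, zero lies in the spectrum of the Laplacian on coexact $1$-forms on $\HH$ \cite{Donnelly}, so there are \emph{almost} closed forms, and these give almost flat connections. We remove the curvature by adding noise whose first-order effect is negligible and whose It\^o term cancels it. Correcting an error by the square of a fast oscillation is Nash's idea \cite{Nash}.

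The entropy estimate combines the concentration argument of \cite{HJNS,Hayes2022} with Popa's spectral gap argument \cite{Popa}. Because the deformation is close to the identity, we need a spectral gap only outside a subspace of $M_n(\C)$ of dimension $o(n^2)$. Convergence of moments already provides this.

\subsection{Outline}

In \S\ref{sec:background}, we recall covering entropy and free stochastic integrals. The estimates for differential forms are proved in \S\ref{sec:forms} and used in \S\ref{sec:connections} to prove Theorem \ref{thm:cocycle}. The entropy estimate is in \S\ref{sec:entropy}, which can be read directly after \S\ref{subsec:types}.

\section{Background}\label{sec:background}

\subsection{Types and covering entropy}\label{subsec:types}

Formulas are built from real and imaginary parts of traces of $*$-polynomials using continuous functions, and suprema and infima over operator norm balls. An \emph{existential} formula is an infimum of a quantifier-free formula. The \emph{type} of a sequence of contractions records the values of all formulas on it, and these types form a compact space.

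For a set $\cO$ of types, let $\Gamma^{(n)}(\cO)$ consist of the sequences of contractions in $M_n(\C)$ with type in $\cO$. Let $K^{\orb}_{I,\eta}(\Gamma^{(n)}(\cO))$ be the least number of unitary conjugation orbits needed to approximate all its members within $\eta$ in $\norm{\cdot}_2$, in each coordinate from the finite set $I$. Then
\[
\Ent^{\cU}(\mu)=\sup_{I,\eta}\ \inf_{\cO\ni\mu\text{ open}}\ \lim_{n\to\cU}\frac1{n^2}\log K^{\orb}_{I,\eta}(\Gamma^{(n)}(\cO)).
\]

\begin{theorem}[{\cite[\S3.5, \S5.3, \S5.4]{Jekel}}]\label{thm:Jekel}
Let $\cM$ be a separable tracial $\Wst$-algebra and $\mathbf y$ a sequence of contractions in $\cM$.
\begin{enumerate}[(1)]
\item If $\mathbf x$ generates $\cM$, then $\mathbf y=\mathbf f(\mathbf x)$ for a quantifier-free definable function $\mathbf f$ whose values, in every tracial $\Wst$-algebra, are sequences of contractions.
\item $h^{\cU}(\Wst(\mathbf y):\cM)$ is the supremum of $\Ent^{\cU}(\mu)$ over the types $\mu$ such that $\mu(\phi)\le\phi^{\cM}(\mathbf y)$ for every existential formula $\phi$.
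\end{enumerate}
\end{theorem}

We use two further facts from \cite[\S3]{Jekel}. On a product of operator norm balls, formulas and definable functions are uniformly continuous for the product $\norm{\cdot}_2$-uniformity, with moduli independent of the algebra. Also, applying quantifier-free definable functions preserves joint convergence in law.

\subsection{Free stochastic integrals}

Let $\cB$ be a tracial $\Wst$-algebra and $\Omega$ a standard $\sigma$-finite measure space. Let $\cS$ be the free Gaussian algebra over $L^2([0,1]\times\Omega)$, with semicircular white noise $W$. Filter $\cB*\cS$ by the algebras $\cB_t$ generated by $\cB$ and the noise before time $t$. Write $(a\otimes b)\#s=asb$. For a family $(V_\omega)_{\omega\in\Omega}$ in a $\mathrm C^*$-algebra, set
\[
\norm{V}_{\row}=\norm*{\int_\Omega V_\omega V_\omega^*\,d\omega}^{1/2}.
\]
Tensors carry the norm of $\cB_t\overline\otimes\cB_t^{\op}$. Our integrands will be sums of a fixed number of elementary tensors, with bounded strongly measurable entries supported on a set of finite measure. They will always map self-adjoint elements to skew-adjoint elements.

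\begin{lemma}\label{lem:BG}
For such an adapted integrand,
\[
\norm*{\int_0^1\!\!\int_\Omega V_{t,\omega}\#W(dt,d\omega)}\le3\left(\int_0^1\norm{V_t}_{\row}^2\,dt\right)^{1/2}.
\]
\end{lemma}

\begin{proof}
We follow Biane and Speicher \cite[Theorem 3.2.1]{BS}, who treat one Brownian motion. By approximation we may assume that $\Omega$ is finite. Let $X_t$ be $i$ times the integral up to time $t$, and put $m_p=\tau(X_t^{2p})$. It\^o's formula gives
\[
m_p'=p\sum_{k+l=2p-2}(\tau\otimes\tau)\Bigl((X_t^k\otimes X_t^l)\int V_{t,\omega}V_{t,\omega}^*\,d\omega\Bigr)
\le2p\norm{V_t}_{\row}^2\sum_{j=0}^{p-1}m_jm_{p-1-j},
\]
where we used $2|x^ky^l|\le x^{k-1}y^{l+1}+x^{k+1}y^{l-1}$ for odd $k,l$. By induction, $m_p$ is at most the corresponding moment of a semicircular element of variance $2\int\norm{V_t}_{\row}^2dt$. Let $p\to\infty$.
\end{proof}

\section{Differential forms on hyperbolic space}\label{sec:forms}

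\subsection{Local operators}

The letter $C$ and the symbol $O(\cdot)$ involve only absolute constants, unless a subscript indicates otherwise. Forms take values in a $\mathrm C^*$-algebra. We write $|\Phi(x)|$ for the largest norm of a value of $\Phi(x)$ on unit vectors, and $\norm{\Phi}=\sup_x|\Phi(x)|$. The row norm of a family of forms likewise includes a supremum over points and unit vectors. Tensors along a geodesic are identified by parallel transport.

Normalize the Haar measure of the unimodular group $G$ so that $g\mapsto go$ sends it to the volume. Polar coordinates about $z$ are denoted by $(r,\xi)$, where $\xi$ is in the unit sphere of $T_z\HH$. For a $2$-form $\Phi$, put
\begin{equation}\label{eq:cone}
(I_z\Phi)(r,\xi)=\int_0^r\frac{\sinh t}{\sinh r}\,(\iota_{\partial_r}\Phi)(t,\xi)\,dt .
\end{equation}
Then $\norm{I_z\Phi}\le\norm{\Phi}$. Let $\cZ$ be the space of bounded smooth closed $2$-forms. By the Poincar\'e lemma, $dI_z\Phi=\Phi$ for $\Phi\in\cZ$.

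All the linear operators on forms below are given by real scalar kernels. Thus they preserve skew-adjointness and commute with bounded linear maps of the coefficients.

\begin{definition}
A \emph{local operator} is such a map $L$ from $\cZ$ to smooth $1$-forms that satisfies $|L\Phi|+|dL\Phi|\le m\norm{\Phi}$ for a compactly supported function $m$. We say it has \emph{mass} at most $\int m$. We write $L_g=g_*Lg^*$ and $\ip{L}\Phi=\int_GL_g\Phi\,dg$.
\end{definition}

For a unit vector $\theta\in T_x\HH$, split $\Phi(\exp_x s\theta)$ into $\theta\wedge\iota_\theta\Phi$ and the remaining part, which is tangent to the sphere about $x$. Let $Q_s\Phi(x)$ and $P_s\Phi(x)$ be the respective averages over $\theta$. Put
\[
\nu(s)=\frac{\vol B(o,s)}{4\pi\sinh^2s}.
\]
Since $\nu'(s)=(s\coth s-1)/\sinh^2s$, this function increases from $0$ to $1/2$.

\begin{lemma}\label{lem:means}
Let $p$ be smooth and compactly supported on $[0,\infty)$, and constant near $0$. There is a local operator $L_p$ of mass at most $C\int|p'|$ such that
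\[
\int_0^\infty p(s)P_s\Phi\,ds+d\ip{L_p}\Phi=\Bigl(\int_0^\infty p\,\nu'\Bigr)\Phi\qquad(\Phi\in\cZ).
\]
\end{lemma}

\begin{proof}
Let $N_s\Phi(x)$ be the average of $(dr\wedge I_z\Phi)(x)$ over the centers $z$ at distance $s$ from $x$. By \eqref{eq:cone},
\[
N_s=\int_0^s\frac{\sinh(s-t)}{\sinh s}Q_t\,dt,\qquad\text{so}\qquad
\frac{d}{ds}N_s=\int_0^s\frac{\sinh t}{\sinh^2s}Q_t\,dt .
\]
Choose an orientation and regard $2$-covectors as vectors. For $v\in T_x\HH$, let $a(\exp_xt\theta)=\ip{\theta,v}$. Stokes' theorem gives
\[
4\pi\sinh^2s\,\ip{P_s\Phi(x),v}=\int_{\partial B(x,s)}a\Phi=\int_{B(x,s)}da\wedge\Phi=4\pi\int_0^s\sinh t\,\ip{Q_t\Phi(x),v}\,dt .
\]
Hence $P_s=\frac d{ds}N_s$ on $\cZ$. Let $\zeta$ be compactly supported with $\zeta'(s)=p'(s)/(4\pi\sinh^2s)$, and put $L_p\Phi=\zeta(r)I_o\Phi$. Its mass is as claimed because $\nu$ is bounded. Finally,
\[
d\ip{L_p}\Phi=\Bigl(\int_{\HH}\zeta(r)\Bigr)\Phi+\int_0^\infty p'(s)N_s\Phi\,ds ,
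\]
and we integrate both terms by parts.
\end{proof}

Fix $k\in C_c^\infty(1,2)$ with $\int k\nu'=1$, and let $S=\int k(s)P_s\,ds$. Then
\begin{equation}\label{eq:S}
S\Phi=\Phi-d\ip{L_k}\Phi\qquad(\Phi\in\cZ).
\end{equation}
The operator $S$ commutes with $G$ and has a smooth kernel supported within distance $2$ of the diagonal. Thus $S\Phi\in\cZ$, and $S\Phi$ and its first two covariant derivatives are bounded by $C\norm{\Phi}$.

\subsection{Almost closed one-forms}

We now write a closed $2$-form, up to an exact term, as an average of products of two almost closed $1$-forms. The first factor is fixed, and the second is a sum of $J$ pieces living at different scales. The point of (3) below is that these pieces are almost orthogonal, which gains a factor of $\sqrt J$ over the bound that follows from (2).

\begin{proposition}\label{prop:linear}
For every sufficiently large integer $J$, there exist a real $1$-form $c$, local operators $T^{\omega_0}$ indexed by a standard probability space $\Omega_0$, a local operator $L$ of mass at most $C$, and $\kappa\in[J/C,CJ]$ with the following properties. The forms $c$ and $T^{\omega_0}\Phi$ are supported where $J^2/2\le r\le4J^2$, with $r=d(o,\cdot)$. For $\omega=(g,\omega_0)\in\Omega=G\times\Omega_0$, put $c_\omega=g_*c$ and $T_\omega=g_*T^{\omega_0}g^*$. Then for skew-adjoint $\Phi\in\cZ$ with $\norm{\Phi}\le1$,
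\begin{enumerate}[(1)]
\item $\norm{c}_{L^2}\le CJ$ and $\norm{dc}_{L^2}\le C/J$;
\item $|T^{\omega_0}\Phi|\le CJe^{-r}$ and $|dT^{\omega_0}\Phi|\le CJ^{-1}e^{-r}$;
\item $\norm{T\Phi}_{\row}\le CJ^{3/2}$ and $\norm{dT\Phi}_{\row}\le CJ^{-1/2}$;
\item $\norm{\int_\Omega T_\omega\Phi\wedge T_\omega\Phi\,d\omega}\le C$;
\item $\int_\Omega T_\omega\Phi\wedge c_\omega\,d\omega=\kappa\,(\Phi-d\ip{L}\Phi)$.
\end{enumerate}
\end{proposition}

On the stated support, the two bounds in (2) have $L^2$-norms at most $CJ^2$ and $C$. By unimodularity, $\int_G|g_*c(x)|^2dg=\norm{c}_{L^2}^2$ for every $x$, and similarly for other forms.

\begin{proof}
\textbf{Construction.} Put $R=J^2$ and $\chi(r)=\chi_0(r/R)$, where $\chi_0\in C_c^\infty(1/2,4)$ is fixed and equals $1$ on $[3/4,3]$. Let $\xi_1,\xi_2,\xi_3$ be the coordinates of $\xi$, and set $c=\chi(r)\,d\xi_1$. Since $|d\xi_1|\le1/\sinh r$, we get (1).

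Fix a nonnegative $f\in C_c^\infty(0,1)$ with integral $1$. For $j=1,\dots,J$, put $\rho_j=R+jJ$ and $f_j(t)=f(t-\rho_j)$. Let $\Psi=S\Phi$. Let $\Psi_t$ and $\eta_t$ be the pullbacks of $\Psi$ and $\iota_{\partial_r}\Psi$ to the unit sphere under $\xi\mapsto(t,\xi)$. Define
\[
\beta_j(r,\xi)=\int_0^r\frac{f_j(t)}{\sinh^2t}\,\eta_t(\xi)\,dt,\qquad b_{j,a}=\ip{\beta_j,d\xi_a}_{S^2}\quad(a=1,2,3).
\]
Then $\beta_j=\sum_ab_{j,a}\,d\xi_a$ and $|b_{j,a}|\le Ce^{-\rho_j}$.

Because the coefficients do not commute, $db_{j,1}\wedge db_{j,1}$ need not vanish. We remedy this by sampling. Let $\Phi_l$ be the three components of $\Phi$ in a measurable orthonormal frame. Inserting the kernel of $S$, we have
\[
b_{j,1}=\sum_l\int_{\HH}\varphi_{j,y,l}\,\Phi_l(y)\,dy ,
\]
where $\varphi_{j,y,l}$ is a smooth real function with $|d\varphi_{j,y,l}|\le Ce^{-r}$. It vanishes unless $|r(y)-\rho_j|\le3$, and it is supported within angular distance $C_1e^{-\rho_j}$ of $y$.

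Partition the shell $|r-\rho_j|\le3$ using the Voronoi cells of a maximal $e^{-\rho_j}$-separated subset of $S^2$. The cells have volume at most $C$. Color them with an absolute number $C_2$ of colors, so that distinct cells of one color are at angular distance more than $2C_1e^{-\rho_j}$. Choose independently and uniformly a color, an index $l$, and a point $y_D$ in each cell $D$. Set
\[
\tilde b_j=3C_2\sum_{D\text{ of the chosen color}}\vol(D)\,\varphi_{j,y_D,l}\,\Phi_l(y_D).
\]
The summands have disjoint supports. Therefore
\begin{equation}\label{eq:sample}
\mathbb E\,\tilde b_j=b_{j,1},\qquad|d\tilde b_j|\le Ce^{-r},\qquad d\tilde b_j\wedge d\tilde b_j=0 .
\end{equation}
Let $\Omega_0$ be the space of these choices, made independently for different $j$, and put $T^{\omega_0}\Phi=\chi\sum_jd\tilde b_j$. Then $dT^{\omega_0}\Phi=\chi'\,dr\wedge\sum_jd\tilde b_j$, and (2) follows.

\textbf{Orthogonality of scales.} Fix $x$, unit vectors $v,v'\in T_x\HH$, and $r>0$. Carry out the construction about $z=\exp_xr\theta$, with any orthonormal frame at $z$. We claim that for $i\ne j$ and any scalar function $\phi$ of $\theta$ with $C^1$-norm at most $C$,
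\begin{equation}\label{eq:orth}
\int_{S^2}\phi(\theta)\sum_adb_{i,a}(v)\,db_{j,a}(v')\,d\theta=O(e^{-2r-J}).
\end{equation}
The vector $(b_{j,a})_a$ is $\beta_j$, viewed as a tangent vector to the unit sphere at $z$. The normal part of its derivative along $v$ is $O(e^{-r-\rho_j})$, which is negligible. The tangential part is $Y_j/\sinh r$, where for $u\perp\partial_r$,
\[
Y_j(u)=\int_0^rf_j(t)\bigl[(\nabla_{v^\perp}\Psi)(\partial_r,u)+\coth t\;\Psi(v^\perp,u)\bigr](t,\xi)\,dt+f_j(r)\,dr(v)\,\Psi_x(\partial_r,u).
\]
Here $v^\perp$ is the component of $v$ orthogonal to $\partial_r$. The point $(t,\xi)$ is $\exp_xs\theta$ with $s=r-t$, so we may regard $Y_j$ as a $1$-form on the unit sphere at $x$. It vanishes unless $r>\rho_j$. It is bounded by $C$, and its derivative in $\theta$ is bounded by $Ce^{r-\rho_j}$.

By symmetry, suppose that $i<j$ and $r>\rho_j$. Then the last term of $Y_i$ vanishes, and $s\ge J-1$ in the integral. Let $\nabla^s$ be the intrinsic derivative on $\partial B(x,s)$, and put $\alpha=I_x\Psi$. Along our geodesic, the outward normal $\partial_s$ equals $-\partial_r$. Hence
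\begin{align*}
(\nabla_{v^\perp}\Psi)(\partial_r,u)&=-\nabla^s_{v^\perp}(\iota_{\partial_s}\Psi)(u)+\coth s\;\Psi(v^\perp,u),\\
\Psi(v^\perp,u)&=(\nabla^s_{v^\perp}\alpha)(u)-(\nabla^s_u\alpha)(v^\perp).
\end{align*}
So the bracket in $Y_i$ is $1/\sinh s$ times a linear combination of first derivatives of bounded $1$-forms on the unit sphere at $x$, with coefficients bounded in $C^1$. Integrate by parts on that sphere. This bounds the left side of \eqref{eq:orth} by $Ce^{-2r}e^{-(r-\rho_i)}e^{r-\rho_j}\le Ce^{-2r-J}$, proving the claim.

At the point $x$, integration over $G$ consists of averaging over the frame at $z$, averaging over $\theta$, and integrating against $4\pi\sinh^2r\,dr$. The frame average turns $db_{i,1}\,db_{j,1}$ into $\frac13\sum_adb_{i,a}\,db_{j,a}$. Expand the integrals in (3) and (4) as sums over $i,j$, using skew-adjointness for (3). By independence and \eqref{eq:orth}, the terms with $i\ne j$ contribute $O(RJ^2e^{-J})$; for $dT\Phi$, the two factors of $dr$ are absorbed into $\phi$. By \eqref{eq:sample}, the diagonal terms contribute $O(RJ)$ and $O(J/R)$ to the two squared row norms, and nothing to (4). This proves (3) and (4).

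\textbf{The average product.} Put $\beta=\sum_j\beta_j$ and $\bar f=\sum_jf_j$. Since $\sum_adb_{j,a}\wedge d\xi_a=d\beta_j$, the left side of (5) is $\frac13\int_{\HH}\chi^2\,d\beta\,dz$, where $\beta$ is formed about $z$. Since $\Psi$ is closed, $d\eta_t=\partial_t\Psi_t$. Integrating by parts in $t$ gives
\[
\sinh^2r\;d\beta=\bar f(r)\Psi+\int_0^r\bigl(2\bar f(t)\coth t-\bar f'(t)\bigr)\Psi^{\tan}(t,\xi)\,dt,
\]
where $\Psi^{\tan}$ is the part tangent to the spheres about $z$. At a fixed $x$, the average of $\Psi^{\tan}(t,\xi)$ over the centers at distance $r$ is $P_{r-t}\Psi(x)$. So the left side of (5) equals
\[
\frac{4\pi}3\Bigl(J\Psi+\int_0^\infty p(s)P_s\Psi\,ds\Bigr),\quad
p(s)=\int\bar f(t)\bigl[2\coth t\;\chi^2(t+s)+(\chi^2)'(t+s)\bigr]dt .
\]
The function $p$ is constant near $0$, satisfies $-CJ/R\le p\le CJ$, and has $\int|p'|\le CJ$. By Lemma \ref{lem:means} and \eqref{eq:S}, (5) holds with
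\[
\kappa=\frac{4\pi}3\Bigl(J+\int p\,\nu'\Bigr),\qquad L=L_k+\frac{4\pi}{3\kappa}L_pS .\qedhere
\]
\end{proof}

\section{Flat connections}\label{sec:connections}

\subsection{Connections and radial gauges}

Let $\sigma$ be a continuous trace-preserving action of $G$ on a tracial $\Wst$-algebra $\cB$. A \emph{connection} will mean a skew-adjoint $\cB$-valued $1$-form $A$ on $\HH$ that is smooth in norm and \emph{equivariant}, that is, $g^*A=\sigma_g(A)$. Its curvature is $F=dA+A\wedge A$, and $d_A=d+[A,\cdot]$ with the graded commutator. Parallel transport along a geodesic $\gamma$ starting at $x$ is defined by $U(x,x)=1$ and $\frac d{dt}U(x,\gamma(t))=U(x,\gamma(t))A(\gamma'(t))$.

For $z\in\HH$, put $u=U(z,\cdot)$ and
\[
A^z=uAu^*-(du)u^*,\qquad F^z=uFu^*,\qquad\Phi^z=dA^z .
\]
The form $A^z$ vanishes at $z$ and on radial vectors. Thus $A^z=I_zF^z$ and $\Phi^z(z)=F(z)$. For any form $\eta$,
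\begin{equation}\label{eq:gauge}
d_A\bigl(\Ad U(\cdot,z)\,\eta\bigr)=\Ad U(\cdot,z)\bigl(d\eta+[A^z,\eta]\bigr).
\end{equation}

\begin{lemma}\label{lem:gauge}
Suppose $\norm{F}\le\delta\le1$. For all $x,y,z\in\HH$,
\[
\norm{A^z}\le\delta,\qquad\norm{U(z,x)U(x,y)U(y,z)-1}\le\pi\delta .
\]
Moreover, $\Phi^z\in\cZ$, $\tau(\Phi^z)=0$, and, uniformly on $\HH$,
\[
\Phi^z=F^z+O(\delta^2),\qquad\Ad U(x,z)\,\Phi^z=\Phi^x+O(\delta^2).
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:cone}. The triple product is the transport of $A^z$ along $[x,y]$. By \eqref{eq:cone}, the integral of $\norm{A^z(\gamma')}$ along that segment is at most $\delta$ times the area of the triangle $xyz$, and this area is at most $\pi$. The two approximate identities follow from these bounds and $\Phi^z=F^z-A^z\wedge A^z$. Finally, $\tau(\Phi^z)=\tau(F)$ is a $G$-invariant scalar $2$-form, hence zero.
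\end{proof}

For a local operator $L$ of mass at most $C$, define the equivariant skew-adjoint form
\[
L^A(x)=\int_G\Ad U(x,go)\,(L_g\Phi^{go})(x)\,dg .
\]
By \eqref{eq:gauge} and Lemma \ref{lem:gauge},
\begin{equation}\label{eq:twist}
\norm{L^A}\le C\delta,\qquad(d_AL^A)(x)=(d\ip{L}\Phi^x)(x)+O(\delta^2).
\end{equation}

We also need some regularity as the center of the gauge varies. To obtain it, we pass to the smoothed connection $A^\flat=A-L_k^A$, marking the associated objects by $\flat$. By \eqref{eq:S} and \eqref{eq:twist},
\begin{equation}\label{eq:flat}
F^\flat(x)=(F-d_AL_k^A)(x)+O(\delta^2)=(S\Phi^x)(x)+O(\delta^2).
\end{equation}
In particular, for small $\delta$, Lemma \ref{lem:gauge} applies to $A^\flat$ with $C\delta$ in place of $\delta$. Put
\[
\alpha_z(x)=\Ad U^\flat(x,z)\,A^{\flat,z}(x).
\]

\begin{lemma}\label{lem:Holder}
If $z=\exp_xr\theta$ and $z'=\exp_xr'\theta'$ with $r,r'\ge r_0\ge1$, then
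\[
|\alpha_z(x)-\alpha_{z'}(x)|\le C\delta\,\bigl(|\theta-\theta'|^{1/2}+\delta+e^{-r_0}\bigr).
\]
\end{lemma}

\begin{proof}
Let $y=\exp_xs\theta$. Since $\norm{A-A^\flat}\le C\delta$, we have $U^\flat(x,y)=U(x,y)+O(s\delta)$. By \eqref{eq:flat} and Lemma \ref{lem:gauge},
\[
\Ad U^\flat(x,y)F^\flat(y)=(S\Phi^x)(y)+O((1+s)\delta^2).
\]
Insert this into \eqref{eq:cone}. The weight $\sinh(r-s)/\sinh r$ is at most $e^{-s}$ and differs from it by $O(e^{s-2r})$. Therefore
\[
\alpha_z(x)=-\int_0^\infty e^{-s}(\iota_\theta S\Phi^x)(\exp_xs\theta)\,ds+O(\delta^2+\delta e^{-r}).
\]
The factor $\iota_\theta S\Phi^x$ is bounded by $C\delta$ and is $C\delta e^s$-Lipschitz in $\theta$. Its increments are thus at most $C\delta e^{s/2}|\theta-\theta'|^{1/2}$, and we integrate.
\end{proof}

\subsection{Cancelling the curvature}

Let $\Omega=G\times\Omega_0$, with $G$ acting on the first factor. A \emph{coefficient} is an equivariant family $(V_\omega)_{\omega\in\Omega}$ of $1$-forms with values in $\cB\otimes\cB^{\op}$ such that the forms and all their derivatives are integrands as in Lemma \ref{lem:BG}, locally uniformly on $\HH$. The stochastic integral of a coefficient is then a smooth, equivariant, skew-adjoint form. If $s$ is a standard semicircular element free from $\cB$, define
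\[
(d_AV_\omega)\#s=d_A(V_\omega\#s),\qquad\cI(V)=\int_\Omega E_{\cB}\bigl[(V_\omega\#s)\wedge(V_\omega\#s)\bigr]d\omega .
\]
Adding noise with coefficient $V$ and drift $H$ to the connection changes its curvature by noise with coefficient $d_AV$ and drift $\cI(V)+d_AH$. We want the first to be much smaller than $\delta$ and the second to be nearly $-F$.

\begin{proposition}\label{prop:control}
If $\delta$ is sufficiently small and $\norm{F}\le\delta$, there are a coefficient $V$, with $\Omega_0$ depending only on $\delta$, and a smooth equivariant skew-adjoint $1$-form $H$ such that
\[
\norm{V}_{\row}+\norm{H}\le C\delta^{4/27},\qquad
\norm{d_AV}_{\row}+\norm{\cI(V)+d_AH+F}\le C\delta^{1+1/27}.
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:linear} with $J=\lfloor\delta^{-4/9}\rfloor$. Then $\delta$ is comparable to $J^{-9/4}$, and the required bounds are $CJ^{-1/3}$ and $C\delta J^{-1/12}$. Put $a_0=J^{-4/3}$ and $a_1=1/(2\kappa a_0)\le CJ^{1/3}$. For $\omega=(g,\omega_0)$ and $z=go$, define
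\begin{align*}
X_\omega(x)&=\Ad U^\flat(x,z)\,(T_\omega\Phi^{\flat,z})(x),\\
X'_\omega(x)&=\Ad U^\flat(x,z)\,(dT_\omega\Phi^{\flat,z})(x),\\
V_\omega(x)&=i\bigl(a_0c_\omega(x)+a_1\ad X_\omega(x)\bigr)\Ad U^\flat(x,z).
\end{align*}
Here $\ad X=X\otimes1-1\otimes X$ and $\Ad U=U\otimes U^*$. The latter is unitary and does not affect row norms. Since $X$ is skew-adjoint, $\norm{\ad X}_{\row}\le2\norm{X}_{\row}$.

At a fixed $x$, Lemma \ref{lem:gauge} and Proposition \ref{prop:linear}(2) let us replace $X_\omega$ and $X'_\omega$ by $T_\omega\Phi^{\flat,x}$ and $dT_\omega\Phi^{\flat,x}$. The operator norms of the errors have $L^2(\Omega)$-norms at most $CJ^2\delta^2$ and $C\delta^2$. Hence
\begin{equation}\label{eq:X}
\norm{X}_{\row}\le CJ^{3/2}\delta,\quad\norm{X'}_{\row}\le CJ^{-1/2}\delta,\quad\Bigl(\int|X_\omega(x)|^2d\omega\Bigr)^{1/2}\le CJ^2\delta .
\end{equation}
In particular, $\norm{V}_{\row}\le C(a_0J+a_1J^{3/2}\delta)\le CJ^{-1/3}$.

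\textbf{The first-order term.} By \eqref{eq:gauge},
\[
d_{A^\flat}V=i\bigl(a_0\,dc+a_1\ad X'+a_0\ad\alpha_z\wedge c+a_1\ad\alpha_z\wedge\ad X\bigr)\Ad U^\flat(\cdot,z).
\]
The first three terms have row norms at most $C\delta J^{-1/12}$, $C\delta J^{-1/6}$, and $C\delta J^{-1/3}$.

The fourth needs care because $\alpha_z$ depends on $\omega$. Put $t=J^{-1/6}$, and partition the directions from $x$ to $z$ into $O(t^{-4})$ sets of diameter at most $t^2$. By Lemma \ref{lem:Holder}, on each set $\alpha_z(x)$ is within $Ct\delta$ of a constant of norm $O(\delta)$. Apply the first bound in \eqref{eq:X} to each constant part and add the squares, and apply the last bound to the remainder. The row norm of the fourth term is then at most
\[
Ca_1\delta\bigl(t^{-2}J^{3/2}\delta+tJ^2\delta\bigr)\le C\delta^2J^{13/6}\le C\delta J^{-1/12}.
\]
Finally, $A-A^\flat$ does not depend on $\omega$, so $\norm{d_AV-d_{A^\flat}V}_{\row}\le C\delta\norm{V}_{\row}$.

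\textbf{The It\^o term.} Use $E_{\cB}(sbs)=\tau(b)$, together with $c\wedge c=0$, $\tau(X)=0$, and $\tau(X\wedge X)=0$. This gives
\[
\cI(V)=-2a_0a_1\int X_\omega\wedge c_\omega\,d\omega+a_1^2\int X_\omega\wedge X_\omega\,d\omega .
\]
Make the same replacement as before. By Proposition \ref{prop:linear}(4) and the operator Cauchy--Schwarz inequality, the second term has norm at most
\[
Ca_1^2(\delta^2+J^{3/2}\delta\cdot J^2\delta^2)\le C\delta J^{-1/3}.
\]
In the first term the replacement costs at most $C\kappa^{-1}J\cdot J^2\delta^2\le C\delta J^{-1/4}$. By Proposition \ref{prop:linear}(5), \eqref{eq:twist} for $A^\flat$, and \eqref{eq:flat},
\[
\cI(V)=-F^\flat+d_{A^\flat}L^{A^\flat}+O(\delta J^{-1/4})=-F+d_A\bigl(L_k^A+L^{A^\flat}\bigr)+O(\delta J^{-1/4}).
\]
Take $H=-L_k^A-L^{A^\flat}$, which has norm $O(\delta)$.
\end{proof}

\subsection{Iteration}

We let $G$ act on $\cB*\cS$ by the free product action, which preserves every $\cB_t$. A finite Euler scheme is enough for our purposes, so we never need to solve a stochastic differential equation.

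\begin{lemma}\label{lem:Euler}
Let $\lambda\in\{0,1\}$, $a>0$, and $0<b\le\delta/100$. Suppose that each connection with $\norm{F}\le\delta$ is assigned a coefficient $V$ on a fixed $\Omega$ and a smooth equivariant skew-adjoint $1$-form $H$, such that
\[
\norm{V}_{\row}+\norm{H}\le a,\qquad\norm{d_AV}_{\row}+\norm{\cI(V)+d_AH+\lambda F}\le b .
\]
Starting from $A_0$ with $\norm{F_0}\le\delta/2$, set
\[
A_{j+1}=A_j+\int_{j/N}^{(j+1)/N}\!\!\int_\Omega V_{j,\omega}\#W(dt,d\omega)+\frac1NH_j ,
\]
where $(V_j,H_j)$ is assigned to the connection $A_j$ over $\cB_{j/N}$. If $N$ is large, then $\norm{F_j}\le\delta$ and $\norm{A_j-A_0}\le3a$ for all $j\le N$, and $\norm{F_N}\le e^{-\lambda}\norm{F_0}+4b$.
\end{lemma}

\begin{proof}
Let $\Delta_t$ be the stochastic integral from $j/N$ to $t$. During the $j$th step, $\norm{\Delta_t}\le3aN^{-1/2}$. By It\^o's product formula, $\Delta\wedge\Delta$ at the end of the step equals $\cI(V_j)/N$ plus the stochastic integral of $\ad\Delta_t\wedge V_j$. Expanding the curvature gives
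\[
F_{j+1}=(1-\lambda/N)F_j+M_j+E_j .
\]
Here $M_j$ is a stochastic integral over the $j$th interval whose integrand has row norm at most $b+Ca^2N^{-1/2}$, and $\norm{E_j}\le b/N+Ca^2N^{-3/2}$. Solve this recursion, and apply Lemma \ref{lem:BG}, with the constant $2\sqrt2$ given by its proof, to the weighted sum of the $M_j$. We obtain
\[
\norm{F_j}\le(1-\lambda/N)^j\norm{F_0}+(1+2\sqrt2)b+Ca^2N^{-1/2}.
\]
For large $N$ this is less than $\delta$, so by induction all the steps are defined. It also gives the bound on $F_N$. The bound on $A_j-A_0$ is Lemma \ref{lem:BG} again.
\end{proof}

\begin{corollary}\label{cor:correction}
Let $\delta$ be sufficiently small, and let $A$ be a connection over $\cB$ with $\norm{F}\le\delta/2$. There is a continuous equivariant skew-adjoint $1$-form $A_\infty$ with values in $\cB*\cB_G$ such that $\norm{A_\infty-A}\le C\delta^{4/27}$ and whose transport satisfies
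\[
U_\infty(x,y)U_\infty(y,z)=U_\infty(x,z)\qquad(x,y,z\in\HH).
\]
\end{corollary}

\begin{proof}
Proposition \ref{prop:control} and Lemma \ref{lem:Euler} with $\lambda=1$ give a connection within $C\delta^{4/27}$ of $A$ whose curvature is at most $\delta/(2e)+\delta/25\le\delta/4$. Repeat with $\delta/2,\delta/4,\dots$, adjoining new free noise each time. The noise spaces together form a countable multiple of $L^2(G)$, so the noise generates a copy of $\cB_G$. The connections converge uniformly, and their transports converge in norm. The last identity follows from Lemma \ref{lem:gauge}.
\end{proof}

\subsection{Construction of the cocycles}

It remains to start from a connection that is so nearly flat that its correction cannot become trivial.

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
It suffices to treat small $\epsilon$ and to prove the norm bound with $C\epsilon$ in place of $\epsilon$. Put $J=\lceil\epsilon^{-8}\rceil$ and $\delta=J^{-2}$, and let $c=\chi\,d\xi_1$ be as in Proposition \ref{prop:linear} for this $J$. To a connection with $\norm{F}\le\delta$, assign
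\[
V_g(x)=i\epsilon J^{-1}(g_*c)(x)\Ad U(x,go),\qquad H=0 .
\]
Then $\cI(V)=0$ and $\norm{V}_{\row}\le C\epsilon$. By \eqref{eq:gauge}, $\norm{d_AV}_{\row}\le C\epsilon(J^{-2}+\delta)\le C\epsilon\delta$. Apply Lemma \ref{lem:Euler} with $\lambda=0$ and $A_0=0$. All the connections in the scheme have norm at most $C\epsilon$, and the last one, $A$, has curvature at most $\delta/2$. Corollary \ref{cor:correction} gives $A_\infty$ with $\norm{A_\infty-A}\le C\epsilon^{64/27}\le C\epsilon^2$.

Set $w_g=U_\infty(o,go)$. Equivariance gives the cocycle identity, and $\norm{w_g-1}\le C\epsilon\,d(o,go)$.

\textbf{A lower bound.} Fix $x=go$. We have $w_g-1=\int_{[o,x]}A+O_x(\epsilon^2)$. By Lemma \ref{lem:gauge}, each connection in the scheme satisfies $U(y,z)=U(o,z)+O_x(\epsilon)$ for $y\in[o,x]$, uniformly in $z$. The It\^o isometry therefore gives
\begin{equation}\label{eq:lower}
\norm{w_g-1}_2=\epsilon\,\psi_J(x)+O_x(\epsilon^2),\qquad\psi_J(x)^2=\frac1{J^2}\int_G\Bigl(\int_{[o,x]}h_*c\Bigr)^2dh .
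\end{equation}
Restrict the last integral to those $h$ for which $z=ho$ has distance $r\in[J^2,2J^2]$ from $o$. For large $J$, the cutoff $\chi$ equals $1$ on $[o,x]$. The frame average of the integrand is then $\frac13|\xi(x)-\xi(o)|^2$, in polar coordinates about $z$. Let $\ell=d(o,x)$, and let $\vartheta$ be the angle of the triangle $oxz$ at $o$. The laws of sines and cosines give
\[
\sinh r\,|\xi(x)-\xi(o)|\ge\frac{\sinh r\,\sinh\ell\,\sin\vartheta}{\sinh d(z,x)}\longrightarrow\frac{\sin\vartheta}{\coth\ell-\cos\vartheta}\qquad(r\to\infty).
\]
Consequently,
\begin{equation}\label{eq:growth}
\liminf_{J\to\infty}\psi_J(x)^2\ge\frac{2\pi}3\int_0^\pi\frac{\sin^3\vartheta}{(\coth\ell-\cos\vartheta)^2}\,d\vartheta .
\end{equation}
By monotone convergence, the right side tends to infinity with $\ell$.

\textbf{Decay at infinity.} Let $G_0=\mathrm{PSL}_2(\C)$ be the identity component of $G$, and consider its unitary representation $g\mapsto w_g\sigma_g$ on $L^2(\cB_G)$. Suppose that it has a nonzero invariant vector $v$. On $L^2(\cB_G)\ominus\C$, the action $\sigma$ is a multiple of the regular representation. Hence the $\sigma$-invariant element $|v|$ is a scalar, and we may take $v$ unitary, with $w_g=v\sigma_g(v)^*$.

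We then have $\norm{\sigma_g(v)-v}_2\le C\epsilon$ whenever $d(o,go)\le1$. Since $G_0$ is nonamenable, its regular representation has a spectral gap, so $\norm{v-\tau(v)}_2\le C\epsilon$. Thus $\norm{w_g-1}_2\le C_3\epsilon$ for \emph{all} $g\in G_0$, with $C_3$ absolute. By \eqref{eq:growth}, we can fix $g\in G_0$, independently of $\epsilon$, with $\liminf_J\psi_J(go)>C_3+1$. This contradicts \eqref{eq:lower} when $\epsilon$ is small.

So there is no invariant vector. By the Howe--Moore theorem \cite{HM}, the matrix coefficient $\tau(w_g)$ tends to zero at infinity on $G_0$. The same holds on $G$, because $w_g$ depends only on $go$.
\end{proof}

\section{Entropy of subalgebras}\label{sec:entropy}

\subsection{A type with positive covering entropy}

Let $\mathbf s=(s_1,s_2,\dots)$ be a free family of standard semicircular elements.

\begin{proposition}\label{prop:criterion}
Let $\cM$ be a separable Connes-embeddable tracial $\Wst$-algebra. Suppose that for every finite subset of $\cM$ and every $\eta>0$ there is a trace-preserving embedding $\Theta:\cM\to\cM*\Wst(\mathbf s)$ such that $\norm{\Theta(y)-y}_2\le\eta$ on that subset and $E_{\cM}\circ\Theta$ is compact on $L^2(\cM)$. Then $h^{\cU}(\cN:\cM)>0$ for every nonamenable $\cN\subseteq\cM$.
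\end{proposition}

The idea is that a unitary conjugating one sample of $\Theta(\cN)$ to another must almost commute with a fixed nonamenability set. Up to a small error there are only $e^{o(n^2)}$ such unitaries. On the other hand, by compactness some element of $\Theta(\cN)$ is nearly orthogonal to $\cM$, and its random matrix model is exponentially unlikely to be near any prescribed matrix.

\begin{proof}
\textbf{Choice of generators.} By Haagerup's characterization of injectivity \cite[Lemma 2.2]{Haagerup}, there are a nonzero central projection $p\in\cN$ and unitaries $y_1,\dots,y_m$ of $\cN p$ such that
\[
\rho=\norm*{\frac1m\sum_{j=1}^my_j\otimes y_j^*}_{\cM\overline\otimes\cM^{\op}}<1 .
\]
In particular, $\cN p$ has no matrix summand, so it is diffuse. Put
\[
\eta'=\tau(p)/28,\qquad\eta=(1-\rho)\eta'/14 .
\]
Choose $\Theta$ for $\{p,y_1,\dots,y_m\}$ and $\eta$. The unitary group of $\cN p$ contains a weakly null sequence, so by compactness it contains $y_0$ with $\norm{E_{\cM}\Theta(y_0)}_2\le\tau(p)/8$. Extend $y_0,\dots,y_m$ to a sequence $\mathbf y$ of contractions generating $\cN$.

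\textbf{The limiting type.} Let $\mathbf x$ be a sequence of contractions generating $\cM$. Choose deterministic sequences of contractions $\mathbf X^{(n)}$ in $M_n(\C)$ converging to $\mathbf x$ in law. Let $\mathbf S^{(n)}$ consist of independent normalized GUE matrices, with their eigenvalues truncated to $[-3,3]$. All limits below are taken along $\cU$.

We use two standard facts. First, $\mathbf S^{(n)}$ converges in law, in probability, to a semicircular family free from any bounded deterministic matrices \cite{Voiculescu}. Second, by Gaussian concentration, a function of $\mathbf S^{(n)}$ that is uniformly continuous for the product $\norm{\cdot}_2$-uniformity differs from its median by more than $t$ with probability at most $2e^{-\gamma n^2}$. Here $\gamma>0$ depends only on $t$ and the modulus of continuity.

By Theorem \ref{thm:Jekel}(1), write $\Theta(\mathbf y)=\mathbf f(\mathbf x,\mathbf s)$, and put $\mathbf Y=\mathbf f(\mathbf X^{(n)},\mathbf S^{(n)})$. Each formula evaluated at $\mathbf Y$ concentrates about its median. By compactness of the type space, the type of $\mathbf Y$ therefore converges in probability to a deterministic type $\mu$.

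Let $\phi=\inf_{\mathbf z}\psi(\cdot,\mathbf z)$ be existential, and let $\mathbf z$ be any admissible tuple in $\cM$. Realize $\Theta(\mathbf z)$ as a quantifier-free definable function of $(\mathbf x,\mathbf s)$ with the same norm bounds. Its value on the matrices participates in the infimum, so $\mu(\phi)\le\psi^{\cM}(\mathbf y,\mathbf z)$. Thus $\mu(\phi)\le\phi^{\cM}(\mathbf y)$, and Theorem \ref{thm:Jekel}(2) gives
\[
h^{\cU}(\cN:\cM)\ge\Ent^{\cU}(\mu).
\]

Now let $Q_n$ be any deterministic contractions, with limit $q$ jointly with $\mathbf X^{(n)}$. Since $\mathbf s$ is free from $\Wst(\cM,q)$, the quantity $\tr_n(Y_0Q_n^*)$ converges in probability to $\tau(E_{\cM}\Theta(y_0)\,q^*)$, which has modulus at most $\tau(p)/8$. As the sequence $Q_n$ was arbitrary, concentration gives $\gamma>0$ such that, for $\cU$-almost every $n$,
\begin{equation}\label{eq:concentration}
\sup_{\norm{Q}\le1}\mathbb P\bigl(\re\tr_n(Y_0Q^*)\ge\tau(p)/2\bigr)\le2e^{-\gamma n^2}.
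\end{equation}

\textbf{The possible conjugating unitaries.} Express $p,y_1,\dots,y_m$ as definable functions of $\mathbf x$ and evaluate at $\mathbf X^{(n)}$. This gives deterministic contractions $P,D_1,\dots,D_m$. Define $\mathsf T$ on $L^2(M_n(\C))$ by
\[
\mathsf T(Z)=\frac1m\sum_{j=1}^mD_jZD_j^* .
\]
Its $*$-moments converge to those of $\frac1m\sum_jy_j\otimes y_j^*$. Hence the spectral subspace $E_n$ on which $|1-\mathsf T|<(1-\rho)/2$ has dimension $o(n^2)$. Also, $\norm{\mathsf T(P)-P}_2\to0$.

Let $\mathcal V_n$ be a maximal $3\eta'$-separated subset of the contractions lying within $\eta'$ of $E_n$, with distances measured in $\norm{\cdot}_2$. Its orthogonal projection to $E_n$ is $\eta'$-separated in the unit ball. Therefore
\[
|\mathcal V_n|\le(3/\eta')^{2\dim E_n}=e^{o(n^2)}.
\]

\textbf{The covering estimate.} Let $\cO$ be a neighborhood of $\mu$. With probability tending to $1$, we have $\mathbf Y\in\Gamma^{(n)}(\cO)$ and
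\[
\max_{1\le j\le m}\norm{Y_j-D_j}_2\le2\eta,\qquad\norm{Y_0-PY_0P^*}_2\le3\eta,\qquad\norm{Y_0}_2^2\ge\tfrac34\tau(p).
\]
Call such samples \emph{good}. Put $K_n=K^{\orb}_{\{0,\dots,m\},\eta}(\Gamma^{(n)}(\cO))$. We can fix at most $K_n$ good samples such that every good $\mathbf Y$ is within $2\eta$ of $U\mathbf Y'U^*$ in coordinates $0,\dots,m$, for one of the fixed samples $\mathbf Y'$ and some unitary $U$.

For this $U$, we have $\norm{UD_j-D_jU}_2\le6\eta$ for $1\le j\le m$. It follows that $\norm{(1-\mathsf T)(UP)}_2\le7\eta$ for $\cU$-almost every $n$. So $UP$ lies within $14\eta/(1-\rho)=\eta'$ of $E_n$, and hence within $3\eta'$ of some $Z\in\mathcal V_n$. The contraction $Q=ZY_0'Z^*$ then satisfies
\[
\norm{Y_0-Q}_2\le2\eta+3\eta+6\eta'\le\tau(p)/4,\qquad\text{so}\qquad\re\tr_n(Y_0Q^*)\ge\tau(p)/2 .
\]
Here $Q$ belongs to a deterministic set with at most $K_n|\mathcal V_n|$ elements. By \eqref{eq:concentration},
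\[
1-o(1)\le2K_n\,e^{o(n^2)}e^{-\gamma n^2}.
\]
Since $m$, $\eta$, and $\gamma$ do not depend on $\cO$, we conclude that $\Ent^{\cU}(\mu)\ge\gamma>0$.
\end{proof}

\subsection{Application to Kleinian groups}\label{subsec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The group $\Lambda$ is countable and linear. By Malcev's theorem it is locally residually finite, so $\cM=L(\Lambda)$ is Connes-embeddable. Hence its amenable subalgebras have entropy zero in the presence of $\cM$ \cite{Hayes2018}.

For the converse, we check the hypothesis of Proposition \ref{prop:criterion}. Since $\Lambda$ is discrete, $L^2(G)\otimes\ell^2$ is a countably infinite multiple of $\ell^2(\Lambda)$. Thus $\cB_G$ is the free product of the $\Lambda$-translates of a copy of $\Wst(\mathbf s)$, and
\[
\cB_G\rtimes\Lambda=\cM*\Wst(\mathbf s).
\]
Let $(u_g)_{g\in\Lambda}$ be the canonical unitaries, and let $w$ be given by Theorem \ref{thm:cocycle}. Then $g\mapsto w_gu_g$ is a representation with the regular trace, so it extends to a trace-preserving embedding $\Theta:\cM\to\cB_G\rtimes\Lambda$. We have
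\[
E_{\cM}\Theta(u_g)=\tau(w_g)u_g,\qquad\norm{\Theta(u_g)-u_g}_2\le\epsilon\,d(o,go).
\]
The identity on the left shows that $E_{\cM}\circ\Theta$ is compact. Since $\Theta$ is $\norm{\cdot}_2$-isometric, the inequality on the right shows that $\norm{\Theta(y)-y}_2\to0$ for every $y\in\cM$ as $\epsilon\to0$. Proposition \ref{prop:criterion} completes the proof.
\end{proof}

\begin{remark}
We do not settle the conjecture for all hyperbolic groups. The hypothesis of Proposition \ref{prop:criterion} implies the Haagerup property, so it excludes infinite groups with property (T). Dimension three enters in Proposition \ref{prop:linear}(1): the decay of $|d\xi_1|^2$ exactly balances the growth of the spheres, which makes a slow cutoff of $d\xi_1$ almost closed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACFI} J.~F. Ariza Mej\'ia, I.~Chifan, A.~Fern\'andez Quero, and A.~Ioana. Amenable absorption in von Neumann algebras of hyperbolic groups. arXiv:2606.10105.

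\bibitem{BelCap} S.~Belinschi and M.~Capitaine. Strong convergence of tensor products of independent G.U.E. matrices. arXiv:2205.07695.

\bibitem{BS} P.~Biane and R.~Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probab. Theory Related Fields} 112, 1998.

\bibitem{BorCol} C.~Bordenave and B.~Collins. Norm of matrix-valued polynomials in random unitaries and permutations. arXiv:2304.05714.

\bibitem{Bowen} L.~Bowen. Equivalence relations that act on bundles of hyperbolic spaces. \emph{Ergodic Theory Dynam. Systems} 38, 2018.

\bibitem{DI} Y.~Dabrowski and A.~Ioana. Unbounded derivations, free dilations, and indecomposability results for $\mathrm{II}_1$ factors. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem{Donnelly} H.~Donnelly. The differential form spectrum of hyperbolic space. \emph{Manuscripta Math.} 33, 1981.

\bibitem{Haagerup} U.~Haagerup. Injectivity and decomposition of completely bounded maps. In \emph{Lecture Notes in Math.} 1132, Springer, 1985.

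\bibitem{Hayes2018} B.~Hayes. 1-bounded entropy and regularity problems in von Neumann algebras. \emph{Int. Math. Res. Not.}, 2018.

\bibitem{Hayes2022} B.~Hayes. A random matrix approach to the Peterson--Thom conjecture. \emph{Indiana Univ. Math. J.} 71, 2022.

\bibitem{HJKE} B.~Hayes, D.~Jekel, and S.~Kunnawalkam Elayavalli. Consequences of the random matrix solution to the Peterson--Thom conjecture. arXiv:2308.14109.

\bibitem{HJNS} B.~Hayes, D.~Jekel, B.~Nelson, and T.~Sinclair. A random matrix approach to absorption in free products. \emph{Int. Math. Res. Not.}, 2021.

\bibitem{HM} R.~Howe and C.~Moore. Asymptotic properties of unitary representations. \emph{J. Funct. Anal.} 32, 1979.

\bibitem{Jekel} D.~Jekel. Covering entropy for types in tracial $\mathrm W^*$-algebras. \emph{J. Log. Anal.} 15, 2023.

\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60, 1954.

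\bibitem{OpenAI} OpenAI. An isomorphism of the free group factors. Preprint, github.com/openai/math, 2026.

\bibitem{PT} J.~Peterson and A.~Thom. Group cocycles and the ring of affiliated operators. \emph{Invent. Math.} 185, 2011.

\bibitem{Popa} S.~Popa. On Ozawa's property for free group factors. \emph{Int. Math. Res. Not.}, 2007.

\bibitem{Shl2009} D.~Shlyakhtenko. Lower estimates on microstates free entropy dimension. \emph{Anal. PDE} 2, 2009.

\bibitem{ShlS1B} D.~Shlyakhtenko. Von Neumann algebras of sofic groups with $\beta_1^{(2)}=0$ are strongly 1-bounded. \emph{J. Operator Theory} 85, 2021.

\bibitem{ShlFuchsian} D.~Shlyakhtenko. On the $\mathrm{II}_1$ factors of Fuchsian groups. arXiv:2609.11074.

\bibitem{Voiculescu} D.~Voiculescu. A strengthened asymptotic freeness result for random matrices with applications to free entropy. \emph{Int. Math. Res. Not.}, 1998.

\end{thebibliography}

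\end{document}
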